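# Configuration spaces of aspherical 2-orbifolds are aspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Roushon's asphericity conjecture: every configuration space of an aspherical 2-orbifold with cone points is aspherical. Thus orbit configuration spaces of aspherical surfaces are $K(\pi,1)$ spaces even when the action is not free. Special cases include the elliptic root arrangements of type $D_n$ and the mirror arrangements of the complex crystallographic groups $G(r,p,n)\ltimes\Lambda^n$.

## 1. Introduction

Let $\Gamma$ act effectively and properly discontinuously on a connected surface $S$, and suppose the points with non-trivial stabiliser are isolated. The orbit configuration space
$$C_n^\Gamma(S)=\{x\in S^n:\ \Gamma x_i\ne\Gamma x_j\text{ for }i\ne j\}$$
covers the configuration orbifold $X_n(O)\subset O^n$ of $O=S/\Gamma$.

For a free action, forgetting a point is a fibre bundle [FN, Xi], so $C_n^\Gamma(S)$ is aspherical when $S$ is. Maassarani [Ma] uses these bundles for finite subgroups of $\mathrm{PGL}_2(\mathbb C)$, after removing all points with non-trivial stabiliser. If such points are kept, the fibres degenerate and the argument fails. Roushon conjectured that asphericity survives [R1, R2].

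**Previous results.** With cone points present and $n$ arbitrary, the known cases recorded in [R2] are:

- $\mathbb C$ with one cone point (Brieskorn [Br], Nakamura [Na]);
- $\mathbb C^*$ with one cone point of order 2 (affine type $B_n$, Callegaro–Moroni–Salvetti [CMS]);
- $\mathbb C$ with two cone points of order 2 (affine type $D_n$, Paolini–Salvetti [PS]).

The case $n=2$ follows from work of Allcock [Al] and Panov–Petrunin [PP1]. For cone points of order 2, the conjecture would follow from Allcock's CAT(0) conjecture, which is open even in type $A$ [PP2]. The recent preprint [OA] on the $K(\pi,1)$ conjecture for Artin groups concerns complexified Tits cones, and its theorem does not cover the spaces considered here in general.

**Theorem A.** *Let $O$ be a connected aspherical 2-orbifold whose singular points are cone points. Then $X_n(O)$ is aspherical for every $n$.*

The orbifold may be open or closed, and orientable or not.

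**Theorem B.** *Let $O$ be a sphere with at least one cone point. Then $X_n(O)$ is aspherical for $n\ge4$, whether or not $O$ is.*

Passing to covers gives the following.

**Corollary C.**

1. *If $S$ is aspherical, then $C_n^\Gamma(S)$ is an aspherical manifold. In particular its fundamental group is torsion-free.*
2. *Let $G\subset\mathrm{PGL}_2(\mathbb C)$ be finite and let $Z\subset\mathbb P^1$ be any finite invariant set. Then $C_n^G(\mathbb P^1\setminus Z)$ is aspherical if $Z\neq\emptyset$, and also if $G\ne1$ and $n\ge4$.*
3. *Let $\Gamma$ be a discrete group of orientation-preserving isometries of $\mathbb C$, and $Z$ a closed discrete invariant set. The complement in $\mathbb C^n$ of the hyperplanes $z_i=\gamma z_j$ $(i\neq j,\ \gamma\in\Gamma)$ and $z_i=a$ $(a\in Z)$ is aspherical.*

Part 3 includes the elliptic arrangements $\{\alpha(z)\in\mathbb Z+\tau\mathbb Z\}$ of types $B_n$, $C_n$, $D_n$. It also includes the mirrors of $G(r,p,n)\ltimes\Lambda^n$, where $r\in\{2,3,4,6\}$ and the lattice $\Lambda\subset\mathbb C$ is invariant under the $r$-th roots of unity.

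**Method.** We cut $O$ into pieces and glue their configuration spaces with Haettel's link criterion, as is done for real arrangements in [H1, Hu, GH]. The new work is to verify the criterion in the presence of cone points. For a disc with one cone point we use a winding-number argument (§3). For a disc with two cone points we use rays in an injective metric space (§4). Three points on a triangle orbifold need a separate argument with Deligne–Mostow ball quotients (§6). Standard facts about arcs and curves on surfaces [FM] are used freely.

## 2. Collars and gluing

### 2.1 Labelled surfaces

A *labelled surface* is a compact surface $M$ with a finite set $P$ of interior points, a finite set $I$ of *particles*, and orders $m(i,p)\in\{2,3,\dots,\infty\}$. Let $X=X_I(M)$ be the orbifold of injective maps $x\colon I\to\operatorname{int}M$, in which particle $i$ sees $p$ as a cone point of order $m(i,p)$. Order $\infty$ means a puncture. Forgetting particles and erasing cone points are maps of orbifolds.

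A superscript $\infty$ means that all orders are replaced by $\infty$. We call that situation *upstairs*. Since $X^\infty$ is the complement of a divisor in $X$, we have $\pi_1X=\pi_1X^\infty/K$ for a normal subgroup $K$.

**Duality.** Let $\mathcal T$ be the orbifold in which the points of $P$ also move, remaining distinct, and in which $\{x_i=p\}$ has order $m(i,p)$. By isotopy extension, the projections
$$\mathrm{Conf}_P(M)\longleftarrow\mathcal T\longrightarrow\mathrm{Conf}_I(M)$$
to ordinary configuration spaces are fibre bundles. The first has fibre $X$. The second has fibre the *dual* $X^*$, whose particles are $P$ and whose cone points are $I$.

### 2.2 Collars

Let $c\subset\partial M$ be a disjoint union of circles and intervals. Choose a product neighbourhood $c\times[0,1)$, and extend its second coordinate by $1$ to a function $\tau$ on $M$. For $J\subset I$ put
$$U_J=\{x:\ \tau(x_j)<1\text{ and }\tau(x_j)<\tau(x_i)\text{ for all }j\in J,\ i\notin J\}.$$
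Choosing a separating level of $\tau$ gives
$$U_J\simeq X_J(c\times[0,1])\times X_{I\setminus J}(M).\tag{2.1}$$

A *collar* with particle set $J$ is a component of the preimage of $U_J$ in the universal cover of $X$. If $X$ is disconnected, we treat each component separately. Write $A\le B$ if $A$ meets $B$ and every particle of $A$ is a particle of $B$. Let $\Delta=\Delta(M,c)$ be the set of collars. It has a least element $0$, and $\Delta=\Delta^\infty/K$ with the induced relation.

We will use the condition

**(I)** every component of every $U_J$ is $\pi_1$-injective in $X$.

By forgetting particles, it suffices to check that $X_J(c'\times[0,1])\to X_J(M)$ is $\pi_1$-injective for each component $c'$ of $c$.

**Lemma 2.1.** *Assume (I). If $A\le B$, then $A\cap B$ is connected. The set $\Delta$ is a poset, and $\Delta_{\le A}$ is the collar poset of $c\times[0,1]$ with the particles of $A$. Forgetting the particles of $A$ induces an order-preserving retraction $r_A\colon\Delta\to\Delta_{\ge A}$.*

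*Proof.* Let $J\subset J'$ be the particle sets. We must show that an element $g\in\pi_1U_J\cap\pi_1U_{J'}$ comes from $U_J\cap U_{J'}$. Write $g=g_1g_2$ according to (2.1). The factor $g_1$ comes from the intersection. The factor $g_2$ is obtained from $g$ by forgetting $J$, so it lies in $\pi_1U_{J'\setminus J}$ and also comes from the intersection.

Consequently the collars below $A$ are those of the first factor of (2.1), and the collars above $A$ are those of the second. This gives the other statements. ∎

Call a poset with least element *good* if every finite subset whose elements pairwise have upper bounds has a join. Call $(M,c)$ *admissible* if, for every subset of the particles, the components of $X$ are aspherical, (I) holds, and $\Delta$ is good. Disjoint unions of admissible pairs are admissible.

### 2.3 Gluing

The $\ell^\infty$ orthoscheme metric identifies an ordered simplex $v_0<\dots<v_r$ with the convex hull of the points $(1,\dots,1,0,\dots,0)$ in $(\mathbb R^r,\ell^\infty)$. We use three results of Haettel.

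- **(H1)** Suppose that, in a finite-dimensional complex with this metric, the star of each vertex $v$ is the order complex of a poset, and that $\mathrm{St}_{\ge v}$ and $(\mathrm{St}_{\le v})^{\rm op}$ are good. Then the complex is locally CUB: it locally has a unique convex geodesic bicombing [H2, Theorem B]. Goodness gives the "no bowtie" and "flag" conditions of that theorem.
- **(H2)** A complex of groups with locally CUB local developments is developable. Its simply connected development is CUB, hence contractible [H2, §2, following BH, III.C.4.17].
- **(H3)** If the order complex of a graded poset is simply connected and satisfies the hypothesis of (H1), it is injective. That is, any family of closed balls $B(y_\alpha,r_\alpha)$ with $d(y_\alpha,y_\beta)\le r_\alpha+r_\beta$ has a common point [H1; H3, §10.2].

**Proposition 2.2.** *If $(M_0,c)$ and $(M_1,c)$ are admissible and $M=M_0\cup_cM_1$ is connected, then $X_I(M)$ is aspherical.*

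*Proof.* Insert $c\times[0,1]$ between the pieces. Let $\tau\colon M\to[0,1]$ be its coordinate, extended by $0$ on $M_0$ and $1$ on $M_1$. The open sets
$$V_J=\{x:\ \tau(x_j)>0,\ \tau(x_i)<1,\ \tau(x_j)>\tau(x_i)\text{ for }j\in J,\ i\notin J\}$$
cover $X$. They intersect only along chains of subsets, and $V_J\simeq X_J(M_1)\times X_{I\setminus J}(M_0)$.

The components of all intersections are aspherical, and the inclusions between them are $\pi_1$-injective. So they define a complex of groups with fundamental group $\pi_1X$, whose simplices are ordered by inclusion of the sets $J$. By Lemma 2.1, the local development at a vertex $v$ is the order complex of a poset with $\mathrm{St}_{\ge v}=\Delta(M_0,c)$ and $\mathrm{St}_{\le v}=\Delta(M_1,c)^{\rm op}$.

By (H1) and (H2), the local groups inject in $\pi_1X$ and the development is contractible. The development is the nerve of the lifted cover of $\widetilde X$, in which all components of intersections are contractible. Hence $\widetilde X$ is contractible. ∎

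### 2.4 Three auxiliary lemmas

Upstairs, collars have a concrete description. The space of collar neighbourhoods of $c$ in $M\setminus P$ is contractible. So, with the particles held fixed, an element of $\Delta^\infty$ is an isotopy class of such neighbourhoods relative to the particles. The order is inclusion up to isotopy. The next lemma is a variant of the lattice property for cut-curves of Crisp and McCammond (see [H1]).

**Lemma 2.3.** *Suppose $M$ is connected, $M\setminus P$ is not a disc, and $c$ is one circle or one interval. Then $\Delta^\infty$ is good.*

*Proof.* Choose a hyperbolic metric with geodesic boundary and with cusps at $P$ and the particles. Represent each non-zero collar by the half-open region between $c$ and a geodesic. The order is then actual inclusion.

Fix a lift $\ell$ of $c$ to the universal cover of $M\setminus P$, with stabiliser $G_\ell$. Given a pairwise bounded finite family, let $W$ be the union of the lifts of its members adjacent to $\ell$. Any two members lie in an embedded collar, so $W\cap gW=\emptyset$ for $g\notin G_\ell$.

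Enlarge $W$ by all discs whose boundaries lie in $W$. The result is still disjoint from its other translates, since each $gW$ is connected and reaches the boundary. It is simply connected, so it projects to an embedded half-open collar containing the family. This collar lies in every upper bound, because the lift of an upper bound is simply connected. ∎

**Lemma 2.4.** *Let $c=c_1\sqcup c_2$ satisfy (I). If $\Delta(M,c_1)$ and $\Delta(M,c_2)$ are good, so is $\Delta(M,c)$.*

*Proof.* By Lemma 2.1, each $\Delta_{\le E}$ is a product of two factors, one for each $c_k$. Suppose a collar $A$ of $c_1$ and a collar $B$ of $c_2$ have an upper bound $E$. Then they have an upper bound $F\le E$ with no further particles. The inequality $r_B(A)\le r_B(F)=F$ forces $F=r_B(A)$. So $r_B(A)$ is their join.

In particular every collar is the join of its two parts. It therefore suffices to treat a pairwise bounded family of collars $A_i$ of $c_1$ and $B_j$ of $c_2$. Put $A=\bigvee A_i$ and $B=\bigvee B_j$. Then $r_{B_j}(A)$ lies above $B_j$ and all $A_i$, hence above $A$. So $A$ has an upper bound with each $B_j$. In the same way $r_A(B)$ lies above $A$ and $B$, and it is the required join. ∎

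**Lemma 2.5.** *Condition (I) holds in each of these cases.*

1. *$M$ is a disc and $c$ is an interval.*
2. *The orders depend only on $p$, and $c$ is a circle of infinite order in $\pi_1^{\rm orb}M$.*
3. *$M$ is connected and not a disc, and $c$ consists of circles.*
4. *$M$ is a disc with two cone points, $c=\partial M$, and the orders are finite and depend only on $i$.*

*Proof.* For (1), erase the cone points.

For (2), let $\bar M$ be the cover corresponding to $\langle c\rangle$. Its interior is an annulus. The space $X_I(c\times[0,1])$ lifts to the cover of $X$ contained in $\bar M^I$. The inclusion of this lift into $\mathrm{Conf}_I(\bar M)$ is a homotopy equivalence. Case (3) follows from (2) by erasing cone points.

For (4), let $Q$ be the open disc with cone points at the particles, so that $X^*=X_2(Q)$. An element of the kernel dies when $P$ is erased. By duality it is obtained by moving the two points of $P$ side by side along a loop $g$ avoiding the particles, and this motion is trivial in $X_2(Q)$. So $g$ lifts to a loop in $\widetilde Q\setminus Y$, where $Y$ is the preimage of the cone points.

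For each $y\in Y$ choose a non-trivial deck transformation $r_y$ fixing $y$. Since $\pi_1^{\rm orb}Q$ is a free product of cyclic groups, $r_y^{-1}r_{y'}$ has infinite order for $y\ne y'$. So the graphs of the $r_y$ form a locally finite family of disjoint planes in $\widetilde Q^2\cong\mathbb R^4$. Their complement $N$ has $H_2(N)=0$, by Alexander duality. The diagonal map $\widetilde Q\setminus Y\to N$ is an isomorphism on $H_1$, since each graph crosses the diagonal once.

By Stallings' theorem [St], this map is an isomorphism on all lower central quotients of $\pi_1$. Free groups are residually nilpotent, so it is $\pi_1$-injective. The loop $(g,g)$ is trivial in $N$, so $g$ is trivial. ∎

## 3. One cone point

Let $Q$ be a closed disc with cone points of orders in $\{2,\dots,\infty\}$. Let $Q^\infty$ be the complement of these points, $\Pi=\pi_1^{\rm orb}Q$, and $\Pi^\infty=\pi_1Q^\infty$. A *side* is a closed disc cut off from $Q$ by one arc in $Q^\infty$.

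**Lemma 3.1 (triangles lift).** *For $i\in\mathbb Z/3$, let $D_i$ be a side and $\gamma_i$ an orbifold path in $D_i$ from $b_i$ to $b_{i+1}$, where both points lie in the interior of the interval $D_i\cap\partial Q$. Let $w$ be the degree of the loop in $\partial Q$ that runs from each $b_i$ to $b_{i+1}$ within $D_i\cap\partial Q$. Suppose that $\gamma_1\gamma_2\gamma_3=1$ in $\Pi$ and $|w|\le1$.*

*Then the $\gamma_i$ are homotopic in the orbifold $Q$ to paths in $D_i\cap Q^\infty$ whose product is trivial in $\Pi^\infty$.*

*Proof.* Take $Q$ to be a round disc in $\mathbb C$. Isotope the three cutting arcs $\kappa_i$ in $Q^\infty$ into general and pairwise minimal position.

Two lifts of these arcs to the orbifold universal cover $\widetilde Q$ cross at most once. Otherwise there is an innermost bigon between lifts of two of the arcs. Its stabiliser preserves each of its edges and is therefore trivial. So it projects to a bigon without cone points, contradicting minimal position.

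Lift the triangle to $\widetilde Q$. Let $A_i$ be the component of the preimage of $D_i$ containing the lift of $\gamma_i$. Each $A_i\cap A_j$ is connected. Indeed, a path in $A_i$ that leaves $A_j$ through a lifted arc $\lambda$ returns through $\lambda$, and it can be shortcut along the interval $\lambda\cap A_i$.

If the three $A_i$ have a common point, take a generic one. Join it to the three vertices within the pairwise intersections, avoiding cone points. This gives the required paths.

Otherwise $A_1\cup A_2\cup A_3$ is not simply connected, so it surrounds a compact complementary region $R$. For each $i$, the region $R$ lies beyond a single boundary arc of $A_i$. So $R$ is a triangle, with corners in the sets $A_{i-1}\cap A_i$. We claim that $R$ contains no cone point.

For $u\in\kappa_i$ let $\nu_i(u)$ be the outward normal of $D_i$. On the contractible set $\kappa_i\times(D_i\setminus\kappa_i)$, let $\psi_i(u,v)\in\mathbb R$ be the continuous angle from $\nu_i(u)$ to $u-v$. Normalise it to be $0$ when $v$ is near $u$ on the inward normal.

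Suppose $u$ is a corner of the component of $D_i\cap D_j$ that contains $v$. Then $\psi_i(u,v)-\psi_j(u,v)$ is the angle in $(-\pi,\pi)$ from $\nu_i(u)$ to $\nu_j(u)$. This is clear for $v$ near $u$, and the difference is locally constant in $v$.

Let $u$ run around the image of $\partial R$, while $v$ runs around the loop in $\partial Q$ that defines $w$. Arrange that $v=b_i$ when $u$ is at the corner in $A_{i-1}\cap A_i$. These intersections are connected, so the preceding paragraph applies at each corner. Hence the winding number of $u-v$, which is $w$, equals the total rotation of the normal along $\partial R$ divided by $2\pi$.

The map $R\to\mathbb C$ is a branched immersion. The argument principle therefore gives
$$|w|=1+\sum_{y\in R}(m_y-1),$$
where $y$ ranges over the points above cone points and $m_y$ is the order. Since $|w|\le1$, the claim follows.

Now join each vertex to the corresponding corner within $A_{i-1}\cap A_i$, avoiding cone points. Together with the edges of $R$, these paths give the required ones. ∎

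Taking one $\gamma_i$ constant gives the same statement for two paths.

Now let $M$ be a disc with one cone point $p$. Let $c\subset\partial M$ be an interval and $b$ the complementary interval. Then $X\simeq\mathcal T$, which fibres over $\mathrm{Conf}_I(M)$. The fibre is the disc $Q$ with cone points of orders $m(i,p)$ at the particles. So $X$ is aspherical.

In this dual picture a collar consists of two data. The first is an isotopy class in $Q^\infty$ of sides $D$ with $D\cap\partial Q=b$; this is the complement of the collar neighbourhood. The second is a component of the preimage of $D$ in $\widetilde Q$; this records the position of $p$. Writing $\Pi_D=\pi_1^{\rm orb}(D,b)$, we obtain:

> **(3.1)** The maximal collars form a $\Pi$-torsor, so any two have a *transition* $[\xi,\xi']\in\Pi$. Below $\xi$ there is exactly one collar for each class $D$. It also lies below $\xi'$ if and only if $[\xi,\xi']\in\Pi_D$.

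The same holds upstairs with $\Pi^\infty$, and lower intervals of $\Delta^\infty$ map isomorphically to those of $\Delta$. Upstairs a maximal collar is given by a simple arc from $b$ to $p$. The transition goes out along one arc and back along the other.

**Proposition 3.2.** *A disc with one cone point, with $c$ an interval, is admissible.*

*Proof.* Only goodness remains. Let $A,B\le\xi$ with $\xi$ maximal. Lift them to $\tilde A,\tilde B\le\tilde\xi$, and let $E$ be the image of $\tilde A\vee\tilde B$ (Lemma 2.3).

Suppose $A,B\le F\le\xi'$ with $\xi'$ maximal. By Lemma 3.1 with $w=0$, the transition $[\xi,\xi']$ has a lift that lies in the groups $\Pi^\infty_D$ of both $A$ and $B$. So $\xi'$ has a lift above $\tilde A$ and $\tilde B$, and hence $E\le F$. Thus $E=A\vee B$.

Given three pairwise bounded collars, choose a maximal upper bound for each pair. The three transitions form a triangle with $w=0$. It lifts, so the three collars have pairwise bounded lifts. These have an upper bound by Lemma 2.3. Goodness follows by induction on the size of the family. ∎

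## 4. Two cone points

**Proposition 4.1.** *Let $M$ be a disc with two cone points $p_0,p_1$, with arbitrary orders. Then $X$ is aspherical. If (I) holds for $c=\partial M$, then $\Delta=\Delta(M,\partial M)$ is good.*

Asphericity follows from Propositions 2.2 and 3.2, by cutting $M$ along an arc into discs $M_0\ni p_0$ and $M_1\ni p_1$. To prove goodness, we turn each collar into a ray in the development of this splitting, by rotating its particles around $\partial M$. We then construct joins using injectivity. Assume $I\neq\emptyset$.

### 4.1 A graph with a Helly property

An edge of the development is determined by its endpoints. To see this, take $g\in\pi_1V_J\cap\pi_1V_{J'}$ with $J\subset J'$, and write $g=g_1g_0$ in $\pi_1X_J(M_1)\times\pi_1X_{I\setminus J}(M_0)$. The factor $g_1$ lies in the edge group. The factor $g_0$ is obtained from $g$ by forgetting $J$ and erasing $p_1$. Since $g\in\pi_1V_{J'}$, it too lies in the edge group.

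So the development is the order complex of a graded poset $\mathcal P=\mathcal P^\infty/K$, and (H3) applies. Let $\mathcal G$ be the bipartite graph of minimal and maximal elements of $\mathcal P$, with comparable elements adjacent. Let $d$ be its metric. Paths and rays may backtrack. Two rays $(\zeta_i)$ and $(\xi_i)$ are *adjacent* if $\zeta_i$ is adjacent to $\xi_i$ for all $i$.

**Lemma 4.2.**

1. *Every closed path of length four in $\mathcal G$ has a* middle: *an element of $\mathcal P$ above its minimal vertices and below its maximal ones.*
2. *Let $\Lambda$ be a countable connected bipartite graph. Every parity-preserving 1-Lipschitz map from a set of its vertices to $\mathcal G$ extends to a graph map $\Lambda\to\mathcal G$.*
3. *Two paths with the same length and endpoints differ by moves that change one interior vertex at a time.*

*Proof.* For $o\in\mathcal G$ put $S_0=\{o\}$, and let $S_{r+1}$ be the set of elements comparable to an element of $S_r$. These sets are alternately up-closed and down-closed. Let $f_o(v)=\min\{r:v\in S_r\}$. On $\mathcal G$ this is $d(o,\cdot)$.

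On a chain, $f_o$ is monotone and takes at most two consecutive values. So its affine extension to $|\mathcal P|$ is 1-Lipschitz. Moreover, if $f_o\le r$ at a point, for an integer $r$, then $f_o\le r$ at all vertices of the smallest simplex containing that point.

By (H3), sets $S_{r_\alpha}(o_\alpha)$ with $d(o_\alpha,o_\beta)\le r_\alpha+r_\beta$ therefore have a common element. Taking four sets $S_1$ gives (1). If the sets are all up-closed or all down-closed, the common element can be taken in $\mathcal G$. Applying this one vertex at a time gives (2).

For (3), let the paths have length $N\ge2$ and end at $y$. Their second vertices have a common neighbour within distance $N-2$ of $y$. Induct on $N$. ∎

### 4.2 Rays upstairs

In this subsection all orders are $\infty$ and the particles are held fixed. An element of $\mathcal P^\infty$ is an isotopy class of arcs separating $p_0$ from $p_1$, with endpoints free on $\partial M$. A vertex of $\mathcal G^\infty$ is a *spoke*: a simple arc from $\partial M$ to $p_0$ or $p_1$. Two spokes are adjacent when they are disjoint and end at different points.

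We use geodesic representatives, orthogonal to $\partial M$ at their endpoints, for a metric as in Lemma 2.3. They are in minimal position. Write $\partial E$ for the inner boundary of a collar $E\in\Delta^\infty$.

Let $\Sigma=\mathbb R\times[-1,1]\to M$ be the branched cover whose deck group is generated by the half-turns about the points $q_j=(j,0)$, $j\in\mathbb Z$. These points lie over $p_0$ and $p_1$ alternately. The preimage of a spoke consists of disjoint *cuts* across the strip, one through each $q_j$ over its endpoint. The preimage of a collar $E$ has a top component $E^+$ bounded by a line $L$, and a bottom component bounded by a line $L'$.

An oriented edge $\zeta\to\zeta'$ *carries* $E$ if

- both spokes cross $\partial E$ exactly once, and
- no particle of $E^+$ lies between the cut of $\zeta$ through $q_j$ and the cut of $\zeta'$ through $q_{j+1}$.

A path carries $E$ if all its edges do.

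For a path $(\zeta_i)$, shift the numbering of the $q_j$ so that $\zeta_i$ has a cut $u_i$ through $q_i$. Let $v_i$ be its next cut, through $q_{i+2}$. The $u_i$ are disjoint and advance to the right, as do the $v_i$. The region between $u_{i+1}$ and $v_i$ is a fundamental domain. If the path carries $E$, the same finitely many particles of $E^+$ lie between $u_i$ and $v_i$ for all $i$.

The half-turn about $q_{i+2}$ preserves $u_{i+2}$ and $v_i$. So these two cuts meet the top and the bottom of $\Sigma$ in opposite orders. For a carried collar, they likewise meet $L$ and $L'$ in opposite orders.

**Lemma 4.3.**

1. *For $t\ge s+2$, the segment $\zeta_s,\dots,\zeta_t$ carries a greatest collar $E_{s,t}$. Hence a ray eventually carries a greatest collar, its* core.
2. *Changing one interior vertex of a path carrying $E$ gives a path carrying $E$.*
3. *Adjacent rays have the same core.*

*Proof.* (1) Suppose the segment carries $E\ne0$. The arcs $\zeta_i\cap E$ are all isotopic in $E$. So $E$ is a regular neighbourhood of $\partial M$ together with arcs to its particles that miss every $\zeta_i$. Suitable lifts of these geodesic arcs lie between $u_i$ and $v_i$ for all $i$.

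These lifts lie in the component $\Omega$, adjacent to the top of $\Sigma$, of the region right of $u_t$ and left of $v_s$. This component is a disc. It misses the bottom of $\Sigma$, and it lies in a fundamental domain. So it embeds in $M$, disjointly from the $\zeta_i$. Together with $\partial M$ it spans a carried collar that contains every such $E$.

The collars $E_{s,t}$ decrease in $t$ and stabilise to a collar $E_{s,\infty}$. These increase in $s$ and stabilise to the core.

(2) The new cut lies between $u_{i-1}$ and $u_{i+1}$, where there is no particle of $E^+$. If it crossed $L$ more than once, it would cut off a half-disc of $E^+$ without particles. This is impossible for geodesics.

(3) Let $(\zeta_i)$ have core $E\neq0$, and let $(\xi_i)$ be adjacent to it. By symmetry, it suffices to show that $(\xi_i)$ eventually carries $E$.

Let $\gamma_i$ be the cut of $\xi_i$ through $q_{i+1}$. It lies between $u_i$ and $v_i$, and the $\gamma_i$ advance to the right. Choose $s$ so that $E_{s,\infty}=E$ and the set of particles of $E^+$ left of $\gamma_i$ is constant for $i\ge s$. Let $t\ge s+2$ be large enough that $E_{s,t}=E$. It remains to show that $\gamma_t$ crosses $L$ only once.

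Suppose not. Then an arc $\lambda\subset\gamma_t$ cuts off an innermost half-disc of $E^+$, which contains a particle $e$. Let $\alpha,\alpha'$ be the components of $\gamma_t$ below $L$ that continue $\lambda$. Closing up $\lambda$ by any path below $L$ gives a loop winding once around $e$.

*Case 1: $e$ is right of $\gamma_t$.* Suppose both $\alpha$ and $\alpha'$ meet the closed left side of some $u_i$ with $i\ge t$. The part of that side below $L$ is connected. So we can close up $\lambda$ below $L$ within the closed left side of $\gamma_i$. This is impossible, since that side is simply connected and does not contain $e$. The left sides of the $u_i$ increase, so one of the two arcs, say $\alpha$, lies between $u_i$ and $v_i$ for all $i\ge t$.

*Case 2: $e$ is left of $\gamma_t$.* Then $e$ is left of $\gamma_s$. If both arcs met the closed right side of $v_s$, we could close up $\lambda$ to the right of $\gamma_s$, which is impossible in the same way. So one of them, say $\alpha$, lies between $u_i$ and $v_i$ for $s\le i\le t$.

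In both cases $\alpha$ lies between $u_i$ and $v_i$ for all $i$ in an interval $[k,l]$, with $k+2\le l\le\infty$ and $E_{k,l}=E$. Since $\alpha$ starts on $L$, the cut $u_{k+2}$ meets $L$ to the left of $v_k$. The order on $L'$ is reversed, so $\alpha$ misses $L'$ and must return to $L$.

The half-disc $H$ between $\alpha$ and $L$ lies between $u_i$ and $v_i$ for the same $i$. So it misses $L'$, contains no $q_j$, and embeds in $M$. Being a geodesic bigon, it contains a particle. Then $E\cup H$ is a larger collar carried on $[k,l]$, a contradiction. ∎

### 4.3 Rays downstairs

Return to arbitrary orders. A path in $\mathcal G$ *carries* $E\in\Delta$ if it has a lift carrying a lift $\tilde E$ of $E$. Call this an *$\tilde E$-lift*.

Cutting $M$ along a spoke $\zeta$ gives a disc with one cone point $p$. Let $c$ consist of the two banks of $\zeta$, and let $b$ be the old boundary. The elements comparable to $\zeta$ form the collar poset of this disc, so (3.1) applies. Let $Q$ be its dual.

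If $\zeta$ crosses $\partial\tilde E$ once, then $\tilde E$ gives a disc $\Omega\subset Q$ attached to the middle of $b$. Let $b^-,b^+$ be points near the two ends of $b$, suitably named. An edge $\zeta^-\to\zeta$ carries $\tilde E$ exactly when $\zeta^-$ can be drawn in $Q\setminus\Omega$ starting at $b^-$. The same holds for $\zeta\to\zeta^+$ with $b^+$. Every homotopy class of paths from $b^+$ to $p$ in $Q^\infty\setminus\Omega$ contains such a spoke. Hence:

> **(4.1)** If $\zeta^-\to\zeta$ carries $\tilde E$, then $\zeta\to\zeta^+$ does if and only if $[\zeta^-,\zeta^+]$ is represented by a path from $b^-$ to $b^+$ in $Q^\infty\setminus\Omega$.

Suppose two edges out of $\zeta$ carry $\tilde E$ and have the same image in $\mathcal G$. They differ by pushing $p$ around a loop in $Q^\infty\setminus\Omega$ that is trivial in $\Pi$. This push lies in $K$ and fixes $\zeta$ and $\tilde E$, so we may apply it to the tail of a lift.

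Thus, if a path has an $\tilde E$-lift starting at a given spoke, then every $\tilde E$-lift of an initial segment starting there extends to the whole path. We may therefore build $\tilde E$-lifts one edge at a time, using any lift of the transition that (4.1) allows.

**Lemma 4.4.**

1. *A ray that eventually carries $E$ and $E'$ eventually carries a common upper bound.*
2. *If a ray eventually carries $E$, every adjacent ray eventually carries a collar $\ge E$.*
3. *If a finite path has an $\tilde E$-lift, then every path with the same length and endpoints has one starting at the same spoke.*

*Proof.* In (1) and (2), discard an initial segment.

(1) Translate the two lifts so that their first edges agree. At the next vertex, the transition is represented in both $Q\setminus\Omega$ and $Q\setminus\Omega'$. Lemma 3.1 with $w=0$ gives a lift represented in both. Continuing, we obtain one lifted ray carrying lifts of both collars. Take its core.

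(2) Let the rays be $(\zeta_i)$ and $(\xi_i)$, and let $\mu_i$ be a middle of $\zeta_i,\zeta_{i+1},\xi_{i+1},\xi_i$. Suppose an $\tilde E$-lift is built up to $\tilde\zeta_i$. At this vertex, $\mu_{i-1}$ and $\mu_i$ give sides $D^-$ and $D^+$, with
$$[\zeta_{i-1},\xi_i]\in\Pi_{D^-},\qquad[\xi_i,\zeta_{i+1}]\in\Pi_{D^+}.$$
The product of these transitions is represented by a path from $b^-$ to $b^+$ in $Q\setminus\Omega$. This is a triangle with $|w|=1$. Lemma 3.1 lifts it, which defines $\tilde\xi_i$ and $\tilde\zeta_{i+1}$.

Let $\tilde\mu_i$ be the unique lift of $\mu_i$ between $\tilde\zeta_i$ and $\tilde\zeta_{i+1}$. By construction it lies between $\tilde\zeta_i$ and $\tilde\xi_i$, and also between $\tilde\zeta_{i+1}$ and $\tilde\xi_{i+1}$. So $\tilde\xi_i$ is adjacent to $\tilde\xi_{i+1}$. We have lifted the two rays to adjacent rays, and Lemma 4.3(3) applies.

(3) By Lemma 4.2(3), it suffices to change one vertex $\zeta_i$ to $\zeta_i'$. Let $\mu$ be a middle of the resulting square, with side $D$ at $\zeta_i$. By Lemma 3.1 with $|w|=1$, we can choose the $\tilde E$-lift so that its transition at $\tilde\zeta_i$ lies in $\Pi_D^\infty$. Then one lift of $\mu$ lies between $\tilde\zeta_i$ and both $\tilde\zeta_{i\pm1}$. So the square lifts, and Lemma 4.3(2) applies. ∎

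### 4.4 Recognising collars by distances

Let $A\ne0$ be a collar, and let $T$ be the Dehn twist along $\partial\tilde A$ for a lift $\tilde A$. Choose its direction so that, whenever $\zeta\to\zeta'$ carries $\tilde A$, so does $\zeta'\to T\zeta$. Here $T\zeta$ agrees with $\zeta$ outside the collar and passes on the other side of the collar's particles. Choose one such edge, and let $\sigma^A$ be the image in $\mathcal G$ of the ray
$$\zeta,\ \zeta',\ T\zeta,\ T\zeta',\ T^2\zeta,\ \dots$$
The twist acts as the braid taking the particles of $\tilde A$ once around $\partial M$. The image of this braid in $\pi_1X$ depends only on $A$. So $\sigma^A$ is well defined up to bounded distance.

**Lemma 4.5.** *Let $\rho$ be a ray in $\mathcal G$.*

1. *If $\rho$ eventually carries a collar $E\ge A$, then $d(\rho_s,\sigma^A_{2s})\le s+O(1)$.*
2. *If $d(\rho_s,\sigma^A_{ks})\le(k-1)s+O(1)$ for an integer $k\ge2$, then $\rho$ eventually carries a collar $\ge A$.*

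*Proof.* (1) Discard an initial segment and work upstairs. If $\rho$ carries $A$ itself, the vertices $T^j\rho_{s-j}$, $0\le j\le s$, form a path of length $s$ from $\rho_s$ to $T^s\rho_0$. This gives the bound.

In general, cut $E$ along $\rho_0$. Choose in it a disc attached to $\partial M$ that contains exactly the particles of $A$. This spans a collar $A'$ carried by $\rho$. There is a homeomorphism $h$ supported in $E$ with $hA'=A$, and $h\rho$ carries $A$.

The spokes $\rho_s$ agree inside $E$ up to isotopy. So each is the image of $\rho_0$ or $\rho_1$ under a homeomorphism supported outside $E$. That homeomorphism commutes with $h$, so $d(\rho_s,h\rho_s)$ is bounded. The first case now applies to $h\rho$.

(2) Take the grid $\mathbb N\times\{0,\dots,N\}$. At each $(s,0)$ attach a path of length $(k-1)s$, ending at a vertex $y_s$. Send $y_s\mapsto\sigma^A_{ks}$ and $(s,N)\mapsto\rho_s$. For large $N$ of the right parity this map is 1-Lipschitz, so it extends by Lemma 4.2(2).

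The bottom row up to $(s,0)$, followed by the path to $y_s$, maps to a path of length $ks$ from $\sigma^A_0$ to $\sigma^A_{ks}$. By Lemma 4.4(3), every initial segment of the bottom row has an $\tilde A$-lift starting at $\zeta$. So the whole row carries $A$. Now apply Lemma 4.4(2) $N$ times. ∎

*Proof of Proposition 4.1.* Lemma 4.5(1) and the triangle inequality give
$$d(\sigma^E_s,\sigma^A_{2t})\le\max(s,2t-s)+O(1)\qquad\text{if }A\le E.\tag{4.2}$$
If $A,B\le E$, then passing through $\sigma^E_{\min(s,t)}$ gives
$$d(\sigma^A_{2s},\sigma^B_{2t})\le2\max(s,t)+O(1).\tag{4.3}$$

Let $\mathcal A$ be a non-empty finite pairwise bounded set of non-zero collars. Let $\mathcal U$ be the countable set of its upper bounds, not yet known to be non-empty. Start all rays $\sigma$ at vertices of the same parity. To the graph $\mathbb N$ attach, for each $s$:

- a path of length $s+e_A$ at the vertex $s$, with its free end sent to $\sigma^A_{2s}$, for each $A\in\mathcal A$;
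- a path of length $s+e_E$ at the vertex $2s$, with its free end sent to $\sigma^E_s$, for each $E\in\mathcal U$.

For large even constants $e_A,e_E$, this assignment is 1-Lipschitz. For two ends of the first kind, use (4.3) and $s+t+|s-t|=2\max(s,t)$. For one end of each kind, use (4.2) and $s+|2s-t|+t\ge\max(s,2t-s)$. For two ends of the second kind, pass through a fixed base vertex.

By Lemma 4.2(2), there is a ray $\rho$ with
$$d(\rho_s,\sigma^A_{2s})\le s+e_A,\qquad d(\rho_{2s},\sigma^E_s)\le s+e_E.$$
By Lemmas 4.5(2) and 4.4(1), $\rho$ eventually carries an upper bound $F$ of $\mathcal A$.

Let $E\in\mathcal U$. Passing through $\rho_{2s}$ gives $d(\sigma^E_s,\sigma^F_{4s})\le3s+O(1)$. By the same two lemmas, $\sigma^E$ eventually carries a collar $E'$ above both $E$ and $F$.

By (4.1), the late transitions of $\sigma^E$ wind $\pm1$ times around each particle of $E'$, modulo the order of that particle. By construction they wind zero times around each particle outside $E$. All orders are at least 2, so $E'$ has the same particles as $E$. Hence $F\le E'=E$, and $F$ is the join of $\mathcal A$. ∎

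## 5. Assembly

**Proposition 5.1.** *Let $M$ be a connected labelled surface with finite orders depending only on $p$, or only on $i$. Suppose $|P|\ge2$, and $|P|\ge4$ if $M=S^2$. Then $X_I(M)$ is aspherical.*

*Proof.* Cut $M$ along nested circles into a chain of pieces. The first is a disc with two cone points. The intermediate ones are annuli with one cone point each. The last is a disc with two cone points if $M=S^2$. Otherwise it has no cone points and is not a disc.

Condition (I) holds for every piece, by Lemma 2.5. The discs are admissible by Proposition 4.1. A piece without cone points is admissible by [FN] and Lemma 2.3. For an annulus, regard either boundary circle as a cone point of order $\infty$. Proposition 4.1 then applies to the other circle, and Lemma 2.4 to both together.

Assign the pieces alternately to $M_0$ and $M_1$, and apply Proposition 2.2. ∎

*Proof of Theorem B.* By Proposition 5.1 we may assume $1\le|P|\le3$. The orbifold $\mathcal T/\mathrm{PGL}_2(\mathbb C)$ fibres over the aspherical moduli space $\mathcal M_{0,n}$ with fibre $X^*$. The dual surface has $n\ge4$ cone points, and its orders depend only on the particle. So $X^*$ is aspherical by Proposition 5.1, and hence so is $\mathcal T/\mathrm{PGL}_2(\mathbb C)$.

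The orbifold $X$ is a principal bundle over this quotient. Its group is the pointwise stabiliser of $P$, which is $\mathrm{Aff}(\mathbb C)$, $\mathbb C^*$ or trivial. Each of these is aspherical. ∎

*Proof of Theorem A, apart from triangle orbifolds with $n=2,3$.* Exhausting $O$ by compact subsurfaces, we may assume it is the interior of a labelled surface $M$.

If $|P|\le1$, then $M$ is neither $S^2$ nor $\mathbb{RP}^2$, since $O$ is aspherical. The case $P=\emptyset$ is [FN]. If $|P|=1$, then $X^*$ is an aspherical 2-orbifold, and duality gives the result.

A sphere with two cone points is not aspherical. So Proposition 5.1 leaves only spheres with three cone points. For these, $n=1$ is trivial and $n\ge4$ is Theorem B. ∎

## 6. Two or three points on a triangle orbifold

Let $O=S^2(m_1,m_2,m_3)$, with $m_1\le m_2\le m_3$ and $\sum1/m_j\le1$. We use the following theorem of Panov and Petrunin [PP1, Theorem 1.2].

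**(PP)** *For a finite reflection group in $U(2)$, the metric completion of the universal cover of its mirror complement is CAT(0).*

### Two points

Allcock [Al, Theorem 1.3] considers a complete non-positively curved manifold with a locally finite union of totally geodesic codimension-two submanifolds removed. He proves that the complement is aspherical, provided the local complements are aspherical and the completed universal cover has CAT(0) tangent cones.

Apply this to the graphs of the deck transformations in $\widetilde O\times\widetilde O$. At each point they form the arrangement of some $G(m,m,2)$. Local fundamental groups inject, as one sees by filling in the graphs that miss the point. So the tangent cones are those of (PP), and $X_2(O)$ is aspherical.

### Three points

Choose weights on $x_1,x_2,x_3,p_1,p_2,p_3$ as follows, and put $e_j=(1-\mu_{x_i}-\mu_{p_j})^{-1}$.

| Case | $\mu_{x_i}$ | $(\mu_{p_1},\mu_{p_2},\mu_{p_3})$ | $(e_1,e_2,e_3)$ |
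|---|---|---|---|
| $m_1\ge3$ | $1/3$ | $(1/3,1/3,1/3)$ | $(3,3,3)$ |
| $m_1=2,\ m_2\ge4$ | $1/4$ | $(1/4,1/2,1/2)$ | $(2,4,4)$ |
| $m_1=2,\ m_2=3$ | $1/3$ | $(1/6,1/3,1/2)$ | $(2,3,6)$ |

In each case $e_j\le m_j$ and the weights sum to 2. Also $(1-\mu_s-\mu_t)^{-1}$ is an integer whenever $\mu_s+\mu_t<1$.

Let $\mathcal M$ be the moduli space of six ordered points of $\mathbb P^1$, where points may coincide if their total weight is less than 1. By Deligne–Mostow [DM], $\mathcal M$ is the quotient of the complex 3-ball by a lattice. The branching order along the divisor $s=t$ is $(1-\mu_s-\mu_t)^{-1}$. We obtain $X_3(O)$ from $\mathcal M$ by deleting the divisors $x_i=x_j$ and $p_i=p_j$, and giving $x_i=p_j$ the order $m_j$.

Centre the ball at any point. Its stabiliser is a unitary reflection group. The space $\mathbb C^3$ splits orthogonally into a trivial summand and one summand for each cluster of coinciding points. We replace these summands by cones.

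- **Two points.** Replace the summand $\mathbb C$ by the cone of infinite angle if the divisor is deleted. Otherwise use the cone of angle $2\pi m_j/e_j\ge2\pi$.
- **Three points.** In the second case of the table, these are three of $x_1,x_2,x_3,p_1$. In the third, they are $p_1$ and two of $x_1,x_2,x_3,p_2$. All retained divisors in such a cluster have $m_j=e_j$. The projective reflection group is the triangle group $(2,2,2)$ or $(2,2,3)$. The deleted mirrors form the arrangement of $A_1\times A_1$, $A_2$ or $G(4,2,2)$. Replace $\mathbb C^2$ by the cone given by (PP).

No other clusters occur. The product $C$ of the new summands is a CAT(0) polyhedral cone. Scalar multiplication lifts to an isometric action $v\mapsto e^{i\theta}v$ of $\mathbb R$ on $C$.

Let $C^\circ$ be the complement of the points over deleted divisors. It is contractible, and near the apex it is the universal cover of a local piece of $X_3(O)$. Pull back the complex hyperbolic metric to this piece and complete it.

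**Lemma 6.1.** *In this metric, a small ball about the apex of $C$ is CAT(−1).*

*Proof.* On $\mathbb C\times C$ define
$$\langle(z,v),(z',v')\rangle=\operatorname{Re}z\bar z'-|v||v'|\cos\angle(v,v'),$$
with angles truncated at $\pi$. For $a,b\ge0$, form $aY+bY'$ using the flat sector spanned by the second coordinates. The CAT(0) inequality in the cone $C$ gives
$$\langle W,aY+bY'\rangle\le a\langle W,Y\rangle+b\langle W,Y'\rangle.$$

For small $v$, put $\hat v=(1,v)/\sqrt{1-|v|^2}$. Define
$$\cosh d(v,v')=\max_{|\theta|\le1}\langle e^{i\theta}\hat v,\hat v'\rangle,$$
where $e^{i\theta}$ acts on both coordinates. The maximum is attained near $\theta=0$, so small rotations of $\hat v$ and $\hat v'$ do not affect it. Rotation by $\theta$ moves directions by at most $|\theta|$, so $d(v,v)=0$. Taking $\theta=0$ shows that $d(v,v')>0$ for $v\neq v'$.

Let $D=d(v,v')>0$. Choose rotated lifts $Y,Y'$ with $\langle Y,Y'\rangle=\cosh D$. The vector
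$$\frac{\sinh(D-s)\,Y+\sinh(s)\,Y'}{\sinh D}\qquad(0\le s\le D)$$
has self-pairing 1, so it represents a point $\gamma(s)$. For every $u$, the pairing inequality gives
$$\cosh d(u,\gamma(s))\le\frac{\sinh(D-s)\cosh d(u,v)+\sinh(s)\cosh d(u,v')}{\sinh D}.\tag{6.1}$$

If $d(u,v)<s<D-d(u,v')$, the right side would be less than 1. So $d$ satisfies the triangle inequality. Applying (6.1) with $u=v$, $u=v'$ and $u=\gamma(s')$ shows that $\gamma$ is a geodesic. Now (6.1) is the CAT(−1) comparison inequality. With $u$ the apex, it also shows that small balls are convex.

On each stratum of $C$, the formula for $d$ is locally the usual formula for complex hyperbolic distance. Each $\gamma$ is a finite concatenation of arcs in strata. So $d$ is the completed complex hyperbolic length metric. ∎

These balls, with the actions of the local fundamental groups, define a Hausdorff groupoid of local isometries. It is non-positively curved, and its orbit space $\mathcal M$ is complete. By Haefliger's developability theorem [BH, III.G.2.15], it is the quotient of a CAT(0) space $\widehat X$.

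The sets $C^\circ$ form an open subset $X'\subset\widehat X$ that covers $X_3(O)$. Every point of $\widehat X$ has arbitrarily small contractible neighbourhoods meeting $X'$ in a contractible set. By the local-to-global principle for weak equivalences [Mc], the inclusion $X'\to\widehat X$ is a weak equivalence. So $X'$ is contractible and $X_3(O)$ is aspherical. This completes the proof of Theorem A. ∎

## References

- [Al] D. Allcock, *Completions, branched covers, Artin groups, and singularity theory*, Duke Math. J. 162 (2013).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Br] E. Brieskorn, *Sur les groupes de tresses*, Séminaire Bourbaki, exposé 401 (1971/72).
- [CMS] F. Callegaro, D. Moroni, M. Salvetti, *The $K(\pi,1)$ problem for the affine Artin group of type $\tilde B_n$ and its cohomology*, J. Eur. Math. Soc. 12 (2010).
- [DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).
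- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.
- [FN] E. Fadell, L. Neuwirth, *Configuration spaces*, Math. Scand. 10 (1962).
- [GH] K. Goldman, J. Huang, *A new class of affine $K(\pi,1)$ arrangements*, arXiv:2512.00318.
- [H1] T. Haettel, *Lattices, injective metrics and the $K(\pi,1)$ conjecture*, arXiv:2109.07891.
- [H2] T. Haettel, *A link condition for simplicial complexes, and CUB spaces*, arXiv:2211.07857.
- [H3] T. Haettel, *Group actions on injective spaces and Helly graphs*, arXiv:2307.00414.
- [Hu] J. Huang, *Cycles in spherical Deligne complexes and application to $K(\pi,1)$-conjecture for Artin groups*, arXiv:2405.12068.
- [Ma] M. Maassarani, *Algebraic invariants of orbit configuration spaces in genus zero associated to finite groups*, arXiv preprint, 2020.
- [Mc] M. McCord, *Singular homology groups and homotopy groups of finite topological spaces*, Duke Math. J. 33 (1966).
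- [Na] T. Nakamura, *A note on the $K(\pi,1)$ property of the orbit space of the unitary reflection group $G(m,l,n)$*, Sci. Papers College Arts Sci. Univ. Tokyo 33 (1983).
- [OA] OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint, 2026.
- [PP1] D. Panov, A. Petrunin, *Ramification conjecture and Hirzebruch's property of line arrangements*, Compos. Math. 152 (2016).
- [PP2] D. Panov, A. Petrunin, *Braid spaces have no geodesic loops*, arXiv:2610.27437.
- [PS] G. Paolini, M. Salvetti, *Proof of the $K(\pi,1)$ conjecture for affine Artin groups*, Invent. Math. 224 (2021).
- [R1] S. K. Roushon, *Quasifibrations in configuration Lie groupoids and orbifold braid groups*, arXiv:2106.08110.
- [R2] S. K. Roushon, *On aspherical configuration Lie groupoids*, arXiv:2309.12198.
- [St] J. Stallings, *Homology and central series of groups*, J. Algebra 2 (1965).
- [Xi] M. Xicoténcatl, *Orbit configuration spaces, infinitesimal braid relations in homology and equivariant loop spaces*, thesis, University of Rochester, 1997.
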